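\documentclass[11pt]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\roman*)}
\newcommand{\A}{\mathbb A}\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\mO}{\mathcal O}\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}\newcommand{\mB}{\mathcal B}
\newcommand{\mR}{\mathcal R}\newcommand{\fC}{\mathfrak C}
\newcommand{\fb}{\mathfrak b}\newcommand{\fn}{\mathfrak n}
\newcommand{\bx}{\mathbf x}\newcommand{\sq}{\sqrt{0^!}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\fold}{\mathrm{fold}}
\newcommand{\Hilb}{\mathrm{Hilb}}\newcommand{\Ob}{\mathrm{Ob}}
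\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Des}{Des}

\title{Hilbert Schemes of Points on Calabi--Yau 4-Folds\\ via Planar Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the Oh--Thomas virtual class of the Hilbert scheme of $n$ points on any projective Calabi--Yau 4-fold $X$ as an element of its rational Chow group. It is an explicit combination of subvarieties that parametrize planar fat points moving along disjoint curves of class $c_3(X)$. The same formula holds on the stack of zero-dimensional sheaves. Wall-crossing had determined the descendent integrals of this class when $H^1(\mO_X)=H^2(\mO_X)=0$. We draw two consequences.
\begin{enumerate}
\item The Cao--Kool formula holds as an identity of zero-cycles.
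\item All descendent integrals are given by a closed formula, with no condition on $X$.
\end{enumerate}
\end{abstract}
\tableofcontents

\section{Introduction}
Virtual classes for oriented moduli spaces of sheaves on Calabi--Yau 4-folds were constructed by Borisov--Joyce \cite{BJ} in homology and by Oh--Thomas \cite{OT} in Chow groups. The basic example is $[\Hilb^n(X)]^{\vir}\in A_n(\Hilb^n(X))$. For large $n$, neither the components nor the dimension of $\Hilb^n(X)$ are known, so this class has been studied through its integrals. Here we compute the class itself.

A Calabi--Yau 4-fold is a smooth connected projective complex 4-fold $X$ with a nowhere vanishing 4-form $\omega$. Nothing is assumed about $H^i(\mO_X)$. All cycles have rational coefficients, and we make no claim about torsion. We use the orientations of \S\ref{sec:ob}, which are multiplicative under disjoint unions and give $[\Hilb^1(X)]^{\vir}=c_3(X)$. The sign convention of \cite{CK,Bo} is obtained by $q\mapsto-q$. We write
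$$
M(q)=\prod_{i>0}(1-q^i)^{-i}=\exp\Big[\sum_{k>0}d_kq^k\Big],\qquad d_k=\sum_{l|k}\frac{k}{l^2}\,.
$$

\paragraph{Earlier results}
Cao--Kool \cite{CK} conjectured that for any line bundle $L$
\begin{equation}\label{CK}
\sum_{n\ge0}q^n\int_{[\Hilb^n(X)]^{\vir}}c_n(L^{[n]})=M(q)^{c_1(L)\cdot c_3(X)}.
\end{equation}
Park \cite[Cor. 0.3]{Pa} and Cao--Qu \cite{CQ} proved this, up to the sign of each coefficient, when $L$ has a smooth connected divisor. Bojko \cite{Bo} used the wall-crossing conjecture of Gross--Joyce--Tanaka \cite{GJT} to deduce \eqref{CK} for all $L$ when $H^2(\mO_X)=0$. If also $H^1(\mO_X)=0$, he obtained all descendent integrals. Bojko--Kuhn--Liu--Thimm \cite{BKLT} have since proved the wall-crossing formula. For $\CC^4$, the K-theoretic analog of \eqref{CK} is due to Kool--Rennemo \cite{KR}.

Wall-crossing sees the image of the virtual class in the homology of a moduli stack. It does not give the class in the homology of $\Hilb^n(X)$, or in its Chow group.

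\paragraph{Planar cycles}
Let $C\subset X$ be an integral curve and $\pi$ a submersion from a Zariski neighbourhood of $C$ to a surface. Let $B_k(C,\pi)\subset\Hilb^k(X)$ be the reduced locus of subschemes that are supported at one point of $C$ and lie in a fibre of $\pi$. It is fibred over $C$ in copies of the punctual Hilbert scheme of the plane, so it has dimension $k$. Fix a very ample $H$, and let $\pi_j:X\dashrightarrow\PP^2$ be given by three general sections of $H^{\otimes j}$. Set
$$
\fb_k(C)=2[B_k(C,\pi_1)]-[B_k(C,\pi_2)]
$$
and extend this linearly to 1-cycles. Its class is independent of the choices by Lemma \ref{lem:b}. Taking unions of subschemes defines a product $\sqcup$ of cycles with disjoint supports in $X$.

\begin{theorem}\label{main}
Let $X$ be any Calabi--Yau 4-fold. Let $C_1,\ldots,C_n$ be 1-cycles with pairwise disjoint supports, each representing $c_3(X)\in A_1(X)$. Then in $A_n(\Hilb^n(X))$
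\begin{equation}\label{eq:main}
[\Hilb^n(X)]^{\vir}=\sum_{\substack{r\ge1,\ k_1,\ldots,k_r>0\\ k_1+\cdots+k_r=n}}\frac{d_{k_1}\cdots d_{k_r}}{r!}\ \fb_{k_1}(C_1)\sqcup\cdots\sqcup\fb_{k_r}(C_r)\,.
\end{equation}
With sheaves in place of subschemes, the same formula holds in $A_0(\mM_n)$, where $\mM_n$ is the stack of sheaves of length $n$. By smooth pullback, it holds on the Quot scheme of length $n$ quotients of any vector bundle.
\end{theorem}

Such $C_i$ exist by Chow's moving lemma. For example, $[\Hilb^2(X)]^{\vir}=\frac12C_1\sqcup C_2+\frac52\fb_2(C_1)$. For every $n$, the virtual class is represented by a cycle of locally planar subschemes, so it comes from the smoothable component.

\paragraph{Tautological insertions}
Let $\rho:\Hilb^n(X)\to S^nX$ be the Hilbert--Chow morphism and $\Delta_k:X\to S^kX$ the diagonal. Addition of zero-cycles makes $\bigoplus_nA_0(S^nX)$ a ring.

\begin{corollary}\label{cor:CK}
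For every $X$ and every line bundle $L$,
$$
\sum_{n\ge0}q^n\rho_*\big(c_n(L^{[n]})\cap[\Hilb^n(X)]^{\vir}\big)=\exp\Big[\sum_{k>0}d_kq^k\,\Delta_{k*}\big(c_1(L)\cdot c_3(X)\big)\Big].
$$
\end{corollary}

\paragraph{Descendent integrals}
A descendent of a family of sheaves is a slant product of a component of its Chern character with a homology class of $X$, even or odd. Let $\mathcal F_n$ be the universal quotient on $X\times\Hilb^n(X)$. The variety $Z_{\vec k}=\prod_{i=1}^r(X\times\PP^{k_i-1})$ parametrizes the family $\mathcal G_{\vec k}=\bigoplus_i\mO_{p_i}\otimes\mO_{\PP^{k_i-1}}(1)^{\oplus k_i}$, where $p_i$ is the point of the $i$th copy of $X$.

\begin{corollary}\label{cor:desc}
For every $X$ and every polynomial $D$ in descendents,
$$
\int_{[\Hilb^n(X)]^{\vir}}D(\mathcal F_n)=\sum_{k_1+\cdots+k_r=n}\frac1{r!}\prod_{i=1}^r\frac{d_{k_i}}{k_i}\int_{Z_{\vec k}}D(\mathcal G_{\vec k})\prod_{i=1}^r p_i^*c_3(X)\,.
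$$
\end{corollary}

\paragraph{4D-2D correspondence}
For a smooth curve $C$ on a surface, Grojnowski and Nakajima \cite[Ch. 9]{Na} express the classes $[C^{[n]}]$ as an exponential of the analogous punctual cycles, with coefficients $\pm1/k$. Replacing $1/k$ by $d_k$ is, up to signs, the universal transformation $U$ of \cite{Bo}. Theorem \ref{main} thus realizes $U$ on the level of cycles.

\paragraph{Method}
We move the intrinsic normal cone by a decomposable 2-form that is defined only near the support of a sheaf. This is a variant of cosection localization \cite{KL,KP}, and it concentrates the cone along a curve. A logarithm for cycles then isolates one punctual class for each length. This step is in the spirit of Li \cite{Li} and of Okounkov's factorization lemma \cite[\S5.3]{Ok}. To compute the punctual class, we deform commuting matrices to $\mathfrak{sl}_2$-modules, as Moore--Nekrasov--Shatashvili \cite{MNS} did for matrix integrals. These modules degenerate to toric cycles, which satisfy enough relations to make the answer planar.

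\section*{Notation}
\begin{center}\begin{tabular}{p{3.3cm}p{10.7cm}}
$\bx=(x_1,\ldots,x_4)$ & Coordinates on $\A^4$, or a quadruple of matrices. Also written $(x,y,z,t)$.\\
$\mN_k$ & The stack of commuting nilpotent quadruples of size $k$.\\
$\mB_k\subset\mN_k$ & The reduced substack $y=t=0$. It is irreducible of dimension $-1$ by Baranovsky \cite{Ba}.\\
$\mN_k(X)\to X$ & The stack of length $k$ sheaves supported at one point.\\
$\fC\subset\Ob$ & The intrinsic normal cone inside the space of obstructions.
\end{tabular}\end{center}

\section{Factorizable cycles}
In this section, we attach to a factorizable cycle a logarithm that lives over the small diagonal. The main point is that its class there does not change in families.

\subsection{Limits of cycles}
We work with quotient stacks of finite type and their Chow groups \cite{EG}. We also allow \emph{spaces} $\widetilde Y/R$, where $\widetilde Y$ is an abelian cone over such a stack, $R\to\widetilde Y$ is a linear map from a vector bundle, and the quotient is taken as a sheaf. A cycle on $\widetilde Y/R$ is an $R$-invariant cycle on $\widetilde Y$. By Schanuel's argument, two presentations become locally isomorphic after adding trivial bundles. So cycles, closures and the limits below do not depend on the presentation.

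A \emph{family} of cycles on $Y$ over a smooth variety $B$ is a linear combination of integral closed subspaces of $Y\times B$ that dominate $B$. By flattening and resolution of singularities, their strict transforms become flat over a sequence $\widetilde B\to B$ of blow-ups in smooth centres. The fibres at points of $\widetilde B$ above $b\in B$ are the \emph{limits at} $b$. Over a curve the limit is unique, and we denote it by $\gamma_b$. The symbol $\lim_u$ means the limit at $u=0$.

Iterated limits in local coordinates, taken in any order, are limits. Limits commute with flat pullbacks, exterior products and closed embeddings, and they may be computed analytically. The fibres of $\widetilde B\to B$ are rationally chain connected, so:
\begin{itemize}
\item[(L)] Any two limits at $b$ are joined by a chain of families over $\PP^1$ whose members are all limits at $b$.
\end{itemize}

\subsection{The logarithm}
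\begin{definition}
A \emph{factorization space} over a variety $P$ consists of spaces $Y_n$ with $Y_0=\mathrm{pt}$, support maps $Y_n\to S^nP$, and associative and commutative open embeddings
$$
Y_{a,b}:=Y_{a+b}\times_{S^{a+b}P}(S^aP\times S^bP)_{\mathrm{disjoint}}\ \subset\ Y_a\times Y_b
$$
over $S^aP\times S^bP$. It may carry a function $\mathsf q$ that is additive under these embeddings. In that case, all cycles are required to be \emph{isotropic}, meaning that they lie in $\{\mathsf q=0\}$.

A cycle on $Y$ is a sequence $\gamma=(\gamma_n)$, where we ignore degrees $n$ above a fixed bound. It is \emph{supported on} $\Sigma\subset P$ if it lies over $\bigsqcup S^n\Sigma$, and \emph{punctual} if it lies over the small diagonals. It is \emph{factorizable} if $\gamma_0=1$ and the \'etale pullback of $\gamma_{a+b}$ to $Y_{a,b}$ is $\gamma_a\times\gamma_b$.
\end{definition}

Define $\alpha\sqcup\beta$ by restricting each $\alpha_a\times\beta_b$ to $Y_{a,b}$, taking its closure in $Y_{a+b}\times_{S^{a+b}P}(S^aP\times S^bP)$, and pushing forward along the finite map to $Y_{a+b}$. Checking at generic points shows that $\sqcup$ is associative and commutative and preserves factorizability.

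Suppose that $\alpha,\beta$ are supported on closed sets $A,B$. Away from the points whose support meets $A\cap B$, the product is an exterior product followed by an open restriction and a closed embedding. The same is true in families. So if $\alpha_u,\beta_u$ are supported on the fibres $A_u,B_u$ of closed subsets of $P\times\A^1$, then:
\begin{itemize}
\item[(D)] $\lim_u(\alpha_u\sqcup\beta_u)=\alpha_0\sqcup\beta_0$ away from the points whose support meets $A_0\cap B_0$.
\end{itemize}

A \emph{path} is a cycle $\Theta(N)$ with coefficients in $\Q[N]$ which is factorizable for all integers $N\ge0$ and has $\Theta(0)=1$. Its derivative $\dot\Theta$ at $N=0$ vanishes on $Y_{a,b}$ for $a,b>0$, so it is punctual.

\begin{definition}
Let $\tau_s$ be a $\mathbb G_a$-action on the factorization space. Set
$$
\alpha*\beta=\lim_s(\alpha\sqcup\tau_s\beta),\qquad\gamma^{*0}=1,\qquad\gamma^{*(N+1)}=\gamma^{*N}*\gamma\,.
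$$
The product $*$ is bilinear and unital, though not necessarily associative. For factorizable $\gamma$, the operator $-*\gamma$ is unipotent, so $\gamma^{*N}$ is a path. Its derivative is the punctual cycle
$$
\Log\gamma=\sum_{j>0}\frac{(-1)^{j-1}}j(\gamma-1)^{*j}.
$$
\end{definition}

Fix a closed subset of $P\times\A^1$ with fibres $\Sigma_u$. Write $\gamma\simeq\delta$ if $\gamma$ and $\delta$ are joined by a chain of $\PP^1$-families of factorizable cycles supported on $\Sigma_0$. Write $\sim$ for the same relation among punctual cycles supported on $\Sigma_0$. Note that $\sim$ respects linear combinations.

\begin{proposition}\label{prop:log}
Suppose that $\Sigma_0\cap\tau_s\Sigma_0=\emptyset$ for $s\ne0$.
\begin{enumerate}
\item If $\gamma_u$ is a family of factorizable cycles supported on $\Sigma_u$, then $\lim_u\Log\gamma_u\sim\Log\gamma_0$.
\item If $\gamma\simeq\delta$, then $\Log\gamma\sim\Log\delta$.
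\item If two paths satisfy $\Theta(N)\simeq\Xi(N)$ for all integers $N\ge0$, then $\dot\Theta\sim\dot\Xi$.
\end{enumerate}
The same holds for cycles invariant under a torus that commutes with $\tau$.
\end{proposition}
\begin{proof}
Let $\simeq_r$ be the finer relation in which the families are constant in degrees below $r$. Let $\alpha_u,\beta_u$ be as in i) and constant in degrees below $r$. We claim that
\begin{equation}\label{exchange}
\lim_u(\alpha_u*\beta_u)\simeq_{r+1}\alpha_0*\beta_0\,.
\end{equation}
Both sides are iterated limits of $\alpha_u\sqcup\tau_s\beta_u$ at the origin, the left one by definition and the right one by (D). In degrees $\le r$, this family is the sum of $(\alpha_u)_r$, $\tau_s(\beta_u)_r$ and a family depending only on $s$. Each of the three has a unique limit, so (L) proves the claim.

Apply \eqref{exchange} with constant $\beta$ at both ends of a $\PP^1$-family. This shows that $-*\beta$ preserves $\simeq_r$ for every $r$. Induction on $N$ now gives
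\begin{equation}\label{powers}
\lim_u\gamma_u^{*N}\simeq_{r+1}\gamma_0^{*N}
\end{equation}
whenever $\gamma_u$ is constant in degrees below $r$.

We conclude by descending induction on $r$. Suppose that ii) holds for $\simeq_{r+1}$, which is trivial for large $r$. Then iii) holds for $\simeq_{r+1}$, because $\Log\Theta(N)$ is a polynomial in $N$ with linear term $N\dot\Theta$. Applied to \eqref{powers}, this proves i) for families that are constant below degree $r$. Using that at both ends of a $\PP^1$-family proves ii) for $\simeq_r$. Finally, all these constructions preserve invariance under a torus.
\end{proof}

\section{Localizing the virtual class to curves}
We now apply the logarithm to the normal cone. The virtual class becomes the exponential of a universal punctual class, and we reduce this class to one computation on $\A^4$. Here $X$ may also be $\A^4$ with its standard volume form.

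\subsection{Obstructions and orientations}\label{sec:ob}
For an isotropic section $s$ of an oriented orthogonal bundle $E$ of even rank, Oh--Thomas define a bivariant class $\sqrt e(E,s)$ localized on the zero locus. We use the following properties from \cite[\S3]{OT} and \cite[\S4]{KP}. The class is multiplicative under direct sums. If $K\subset E$ is an isotropic subbundle orthogonal to $s$, then
\begin{equation}\label{reduction}
\sqrt e(E,s)=e(K,s)\circ\sqrt e(K^\perp/K,s)\,.
\end{equation}
A smooth zero scheme of the expected codimension in a smooth variety is counted with the sign of the maximal isotropic subbundle $\im(ds)$.

For $r\gg0$, the scheme $\mathrm{Quot}(\mO_X^r,n)$ is open in a vector bundle over $\mM_n$, with complement of large codimension. It therefore computes the Chow groups of $\mM_n$. We replace $\mM_n$ by it, or by an affine bundle over it, whenever convenient.

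Let $\Ob\to\mM_n$ be the functor of relative groups $\Ext^2(F,F)$, with the Serre form $\mathsf q$. The intrinsic normal cone defines a cycle $\fC$ on $\Ob$. These data depend only on a neighbourhood of the support of $F$ with its volume form. Hence $\Ob$ is a factorization space over $X$, and $\fC$ is factorizable.

A \emph{model} is a complex of vector bundles $B\xrightarrow dE\xrightarrow{d^\vee}B^\vee$, with $E$ orthogonal of even rank, together with an isometry of functors $\ker(d^\vee)/B\cong\Ob$. After rescaling the forms by universal constants, we have three examples.
\begin{enumerate}
\item On $\Hilb^n(X)$, take the self-dual resolution of $R\mathrm{Hom}(I,I)_0$ used in \cite[\S4]{OT}. The isomorphisms $\Ext^2(I,I)_0\cong\Ext^1(I,\mO_Z)\cong\Ext^2(\mO_Z,\mO_Z)$ hold after any base change. They respect obstruction classes and Serre forms up to sign (compare \cite[\S4]{Pa}).
\item On an affine Jouanolou torsor over the Quot scheme, take the middle three terms of a self-dual resolution of $R\mathrm{Hom}(F,F)$. One obtains $E$ from any locally free resolution by reducing along the isotropic subcomplex of terms of degree $\ge3$. Pullback classes of this kind are studied in \cite[\S2]{BKLT}.
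\item For $X=\A^4$, the Koszul resolution gives the \emph{matrix model} (see \cite{KR}). Here $\mM_n\subset[\mathfrak{gl}_n^4/GL_n]$ is cut out by the isotropic section $\mathsf c(\bx)=([x_i,x_j])$ of $E=\mathfrak{gl}_n\otimes\Lambda^2\CC^4$, with $\mathsf q(\xi)=\tr(\xi\wedge\xi)$ and $d=d\mathsf c$. The cycle $\fC$ is the limit of the graphs $\{\epsilon\,\xi=\mathsf c(\bx)\}$, so it is isotropic.
\end{enumerate}
Given an oriented model and an isotropic cycle $\Theta$ on $\Ob$, set $\sq\Theta=\sqrt e(E,\xi)\cap\Theta$, where $\xi$ is the tautological section. This is a class on any closed substack over which $\Theta$ lies, and it commutes with specialization. The orientation of $E$ also orients each vector space $\Ext^2(F,F)=(\im d)^\perp/\im d$.

\begin{lemma}\label{lem:model}
The operation $\sq$ depends on the oriented model only through these pointwise orientations. The pointwise orientations of two oriented models differ by a locally constant sign.
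\end{lemma}
\begin{proof}
Let $\Theta$ be a prime cycle dominating a variety $W$. After a modification of $W$, the saturation $K$ of $\im d$ is a subbundle. Then $K^\perp/K$ is the obstruction sheaf on $W$ modulo torsion, so it is independent of the model. The strict transform of $\Theta$ is the preimage in $K^\perp$ of a cycle on $K^\perp/K$. By \eqref{reduction}, that cycle computes $\sq\Theta$.

For the second statement, restrict to a smooth curve germ. The subspace $K_0/\im d_0$ of the special obstruction space is the image of the torsion. Reduction along it relates the special orientation to the generic one, by a rule that does not involve the model.
\end{proof}

Orient the matrix model so that $\Lambda=\mathfrak{gl}_n\otimes(\partial_t\wedge\CC^4)$ is positive. The resulting pointwise orientations are multiplicative for sheaves with disjoint supports. Indeed, after acting by $SL_4$ we may assume that $t$ separates the supports. Then the off-diagonal part of $\im d$ is a graph over the off-diagonal part of $\Lambda$, so it is positive.

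On a general $X$, orient $\Ext^2(F,F)$ using volume-preserving coordinates at each point of the support. Jets of volume-preserving coordinate changes form a connected group. So by Lemma \ref{lem:model} this is well defined, and every model has a unique orientation inducing it. Set $[\mM_n]^{\vir}=\sq\fC_n$. By the lemma, its pullback to $\Hilb^n(X)$ is the Oh--Thomas class. For $n=1$ it is $\sqrt e(\Lambda^2T_X)=c_3(X)$.

\subsection{Moving the cone by a 2-form}
The next lemma is a form of the cone reduction of Kiem--Li \cite{KL}.

\begin{lemma}\label{lem:trace}
Let $x_i,\xi_{ij}$ be matrices over $\CC[[u]]$ with $[x_i,x_j]=\epsilon\,\xi_{ij}$, where $0\ne\epsilon\in u\CC[[u]]$. Then $\tr(g(\bx)\xi_{ij})$ vanishes at $u=0$ for every noncommutative polynomial $g$.
\end{lemma}
\begin{proof}
By cyclicity of the trace, all partial derivatives of $f=\tr(g(\bx)[x_i,x_j])$ lie in the ideal of the commuting scheme. Along the arc, $df/du$ is therefore divisible by $\epsilon$. As $f(0)=0$, it follows that $f$ is divisible by $u\epsilon$.
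\end{proof}

For a vector bundle $P$ on $X$, let $P^{[n]}\to\mM_n$ be the space of sections of $P$ over the subscheme cut out by the annihilator of the universal sheaf. It is a coherent sheaf, and we make it a space by presenting it by vector bundles. Over $\Hilb^n(X)$, it is the tautological bundle. Both $P^{[n]}$ and $Y_n(P)=\Ob\times_{\mM_n}P^{[n]}$ are factorization spaces over the total space $P$. For a cycle on $P^{[n]}$, let $\cl\in A_*(\mM_n)$ be its class under homotopy invariance. For a cycle on $Y_n(P)$, define $\cl$ by first applying $\sq$.

Let $\sigma:P\to\Omega^2_X$ be a morphism of $X$-schemes with $\sigma\wedge\sigma=0$. Contracting the bivector $\varpi=\sigma/\omega$ with the square of the Atiyah class gives a map $\hat\sigma:P^{[n]}\to\Ob$. We normalize it to be $(\varpi_{ij}(\bx))$ in the matrix model. Define
$$
\Gamma_\sigma=\lim_\mu\,(\fC+\mu^{-1}\hat\sigma)\qquad\text{on }Y(P)\,.
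$$

\begin{lemma}\label{lem:Gamma}
The cycle $\Gamma_\sigma$ is isotropic, factorizable and supported on $\{\sigma=0\}$, and $\cl\Gamma_\sigma=\sum_n[\mM_n]^{\vir}$. For a family $\sigma_u$ of such maps, $\lim_u\Gamma_{\sigma_u}\simeq\Gamma_{\sigma_0}$ with supports on $\{\sigma_0=0\}$.
\end{lemma}
\begin{proof}
Work locally in the matrix model. We have
$$
\tr\big(g(\bx)\varpi_{ij}(\bx)\big)=\sum_p\mathrm{length}(F_p)\,g(p)\varpi_{ij}(p)\,.
$$
So $\hat\sigma$ is isotropic. It is orthogonal to $\fC$ by Lemma \ref{lem:trace}. Hence $\fC+\mu^{-1}\hat\sigma$ is a $\PP^1$-family of isotropic factorizable cycles, equal to $\fC$ at $\mu=\infty$. On this family, $\mu\tr(g\,\xi_{ij})=\tr(g\,\varpi_{ij})$ for all $g$. At $\mu=0$, this forces $\sigma$ to vanish at each point of the support. The same argument applies to all limits of $\fC+\mu^{-1}\hat\sigma_u$ at $\mu=u=0$, so (L) gives the last claim.
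\end{proof}

\subsection{The exponential formula}
From now on, let $V=\CC^2$ and let $p:P\to X$ be the bundle $(\Omega^1_X\otimes V)^{\oplus2}$, with points $(\phi,\psi)$. Set
$$
\sigma(\phi,\psi)=\phi_1\wedge\phi_2,\qquad\tau_s(\phi,\psi)=(\phi+s\psi,\psi),\qquad\Gamma=\Gamma_\sigma,\qquad\Pi=\sq\Log\Gamma\,.
$$
The locus $\Sigma=\{\sigma=0\}$ has codimension 3 in each fibre. The reduced punctual part of $P^{[k]}$ is presented by a vector bundle over $\mN_k(X)\times_XP$. So we may view $\Pi_k$ as a class on $\mN_k(X)\times_X\Sigma$.

In this subsection $X$ is projective. Call a closed subset of a vector bundle $P'$ over $X$ \emph{negligible} if it has codimension at least 5.

\begin{lemma}\label{lem:neg}
The following hold for cycles on $Y(P')$ or on $P'^{[n]}$.
\begin{enumerate}
\item If the support of every point of $\Theta$ meets a negligible set $D$, then $\cl\Theta=0$.
\item Let $\alpha,\beta$ be supported on $A,B$, with $A\cap B$ negligible. Then $\cl(\alpha\sqcup\beta)$ can be computed from the classes $\sq\alpha$ and $\sq\beta$ with supports on $A$ and $B$.
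\item Let $\alpha_u$ be a family over $\A^1$ supported on $A_u$, and let $\beta$ be supported on $B$. Then $\cl(\alpha_u\sqcup\beta)$ is the same for all $u$ such that $A_u\cap B$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to a reduced finite cover $W\to\mM_n$ that labels the points of the support. By evaluating at these points, we reduce i) to showing that $A_*(W\times_XD)\to A_*(W\times_XP')$ is zero. By \cite[Prop. 3.3]{Fu}, this map is computed by taking closures in $\PP(P'\oplus\mO)$ and capping with the top Chern class of the universal quotient bundle. That operational class vanishes on $\overline D$, because $\dim\overline D<\mathrm{rk}\,P'$. Parts ii) and iii) follow from i), the multiplicativity of $\sqrt e$, and (D) together with the description of $\sqcup$ preceding it.
\end{proof}

Superscripts $(i)$ will denote pullbacks from the $i$th summand of $P^{\oplus r}$.

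\begin{proposition}\label{prop:exp}
We have $\sum_n[\mM_n]^{\vir}=\sum_r\frac1{r!}\cl\big(\Pi^{(1)}\sqcup\cdots\sqcup\Pi^{(r)}\big)$.
\end{proposition}
\begin{proof}
The cycle $\Gamma=\Gamma[\phi]$ does not depend on $\psi$. Let $\Xi$ be a product of cycles on other copies of $P$, each supported on its own $\Sigma$. Let $\phi'$ belong to one more copy. For general $s$,
$$
\cl\big(\Gamma^{*(N+1)}\sqcup\Xi\big)=\cl\big(\Gamma^{*N}\sqcup\Gamma[\phi-s\psi]\sqcup\Xi\big)=\cl\big(\Gamma^{*N}\sqcup\Gamma[\phi']\sqcup\Xi\big).
$$
Both steps use Lemma \ref{lem:neg} iii), the second with the family $\Gamma[(1-u)(\phi-s\psi)+u\phi']$. The relevant intersections of supports have codimension 6.

By induction, $\cl\big(\bigsqcup_i(\Gamma^{*N_i})^{(i)}\big)$ is the class of a product of $\sum N_i$ independent copies of $\Gamma$. It therefore equals $f(N_1+\cdots+N_r)$, where $f(N)=\cl\Gamma^{*N}$ is a polynomial. Comparing the coefficients of $N_1\cdots N_r$ and using Lemma \ref{lem:neg} ii), we get $f^{(r)}(0)=\cl(\Pi^{(1)}\sqcup\cdots\sqcup\Pi^{(r)})$. Taylor's formula for $f(1)=\cl\Gamma$ finishes the proof.
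\end{proof}

\subsection{Universality of the punctual class}\label{sec:univ}
Recall that $A^*_{SL_4}=\Q[c_2,c_3,c_4]$. If $G\subset SL_4$ is a parabolic subgroup or a torus, possibly trivial, then by \cite{EG,Br}
\begin{equation}\label{change}
A^G_*(\mN_k)=A^{SL_4}_*(\mN_k)\otimes_{A^*_{SL_4}}A^*_G\,.
\end{equation}
The bundle of jets of volume-preserving coordinates on $X$ reduces to $SL_4$ over an iterated affine bundle $X'\to X$. So any $b\in A^{SL_4}_*(\mN_k)$ defines a class on $\mN_k(X)$. For a cycle $Z$ on $X$ or on $P$, let $Z\cdot b$ be the refined intersection of $Z$ with this class over $X$.

Let $\Sigma^\circ\subset\Sigma$ be the locus where $\phi$ has rank one. Let $l$ be the first Chern class of the line spanned by $\phi_1,\phi_2$ there. We claim that there are classes $\Pi_{k,i}\in A^{SL_4}_{i-1}(\mN_k)$ such that for all $X$
\begin{equation}\label{univ}
\Pi_k|_{\Sigma^\circ}=\sum_{i=0}^3\big(l^i\cap[\Sigma^\circ]\big)\cdot\Pi_{k,i}\,.
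\end{equation}
For $X=\A^4$, the class $\Pi_k$ is equivariant under $SL_4\times SL(V)$. The rank one tensors $\phi$ form a single orbit. Its stabilizer is an extension by $\mathbb G_a$ of the parabolic subgroup of $SL_4$ fixing a line. So \eqref{change} gives \eqref{univ} equivariantly.

Each step in the construction of $\Log\Gamma$ is analytically local over $S^nX$ and commutes with volume-preserving biholomorphisms. Over $X'$, the cycle $(\Log\Gamma)_k$ is therefore associated with the invariant cycle at the origin of $\A^4$. By Lemma \ref{lem:model}, we may compute $\sq$ of it in the associated matrix model. This proves \eqref{univ} for all $X$.

Let $\overline\Pi_{k,i}$ be the underlying non-equivariant classes. On $\A^4$, set $W=xy+z^2/2$. Let $\Gamma_{\fold}$ be the cycle on $\Ob$ defined by the fixed form $dt\wedge dW$. It is supported on the $t$-axis, and we take its logarithm using translation in $z$.

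\begin{proposition}\label{prop:test}
We have $\overline\Pi_{k,1}=0$ and $\overline\Pi_{k,0}\times[\A^1]=\sq(\Log\Gamma_{\fold})_k$.
\end{proposition}
\begin{proof}
Over $X=\A^4$, consider two families of affine-linear maps $j_u:P'\to P$:
\begin{align*}
\text{(a)}\quad&P'=P,&&j_u(\phi,\psi)=\big((dt,dW)+u\phi,\ (0,dz)+u\psi\big),\\
\text{(b)}\quad&P'=\A^1\times P,&&j_u(a,\phi,\psi)=\big((dt,a\,dz)+u\phi,\ (0,dz)+u\psi\big).
\end{align*}
Let $\tau_s$ act on $(\phi,\psi)$ as before, and let it also translate $z$ in case (a) and $a$ in case (b). For $u\ne0$, the map $j_u$ is smooth. It satisfies $j_u^*\tau_s\Gamma=\tau_sj_u^*\Gamma$, because $\Gamma$ is invariant under translations of $\A^4$. Hence $j_u^*\Log\Gamma=\Log\Gamma_{\sigma\circ j_u}$. In both cases, the zero locus of $\sigma\circ j_0$ is disjoint from its translates. Proposition \ref{prop:log} and Lemma \ref{lem:Gamma} then give
$$
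j_0^!\,\Pi=\sq\Log\Gamma_{\sigma\circ j_0}\,.
$$
In case (a), $j_0$ meets $\Sigma^\circ$ transversally over the $t$-axis. This proves the second claim.

In case (b), we have $\sigma\circ j_0=a\,dt\wedge dz$. So the right-hand side is equivariant under $SL_2\times SL_2$ acting on $\langle dt,dz\rangle\oplus\langle dx,dy\rangle$. Let the maximal torus of this group have weights $\pm l,\pm m$. Let it act on $V$ with weights $\mp l$, so that $j_u$ is equivariant. The normal space of $\Sigma^\circ$ at $(dt,0)$ has weights $0,l+m,l-m$, and $a$ moves in the direction of weight $0$. The excess intersection formula gives
$$
j_0^!\,\Pi_k=(l^2-m^2)\sum_il^i\,\Pi_{k,i}\,.
$$
This class is invariant under the Weyl reflection $l\mapsto-l$, so $(l^2-m^2)(l\,\Pi_{k,1}+l^3\Pi_{k,3})=0$. Use \eqref{change} to reduce this modulo $c_2,c_3,c_4$. We obtain $2l^3\,\overline\Pi_{k,1}=0$ in
$$
A_*(\mN_k)\otimes_\Q\Q[l,m]/(l^2+m^2,\ l^2m^2)\,.
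$$
As $l^3\ne0$ in the second factor, $\overline\Pi_{k,1}=0$.
\end{proof}

\section{Computing the punctual class}
This section takes place in the stack of quadruples of matrices. Its goal is the following statement.

\begin{theorem}\label{thm:local}
For every $n$, the class $\overline\Pi_{n,0}\in A_{-1}(\mN_n)$ is a rational multiple of $[\mB_n]$.
\end{theorem}

\subsection{Deformation to \texorpdfstring{$\mathfrak{sl}_2$}{sl2}-modules}
Normalize $\mathfrak{sl}_2$ by $[h,e]=e$, $[h,f]=-f$, $[e,f]=h$. Let $V_k$ be its irreducible module of dimension $k$. Let $\mR_n$ be the stack of $n$-dimensional modules with two commuting endomorphisms $\zeta,t$. These stacks form a factorization space over $\A^2$, and we let $\tau_s$ translate $\zeta$. The part of $\mR_n$ with underlying module $\bigoplus V_k^{m_k}$ is the product of the stacks of commuting pairs of sizes $m_k$. Let $\mR_{k,m}\cong\mB_m$ be the locus where the module is $V_k^m$ and $\zeta,t$ are nilpotent. Define
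$$
\iota_{\hbar,\kappa}(e,f,h,\zeta,t)=(\hbar e,\ \kappa f,\ \hbar h+\zeta,\ t),\qquad R_{k,m}=\lim_\hbar\lim_\kappa\iota_{\hbar,\kappa}(\mR_{k,m})\,.
$$
Suppose that $\hbar\kappa\neq0$, and that the eigenvalues of $\zeta$ are either small compared to $\hbar$ or lie in a fixed general finite set. Then $h$ is a function of $z=\hbar h+\zeta$, so $\iota_{\hbar,\kappa}$ is a closed embedding on this locus.

\begin{lemma}\label{lem:sl2}
The class $\overline\Pi_{n,0}$ is a linear combination of the $R_{k,m}$ with $km=n$.
\end{lemma}
\begin{proof}
\emph{Step 1: deforming the cone.} Up to sign, the bivector of $dt\wedge dW$ has components $\varpi_{12}=z$, $\varpi_{23}=y$, $\varpi_{31}=x$ and $\varpi_{i4}=0$. The section $\mathsf c-\hbar\varpi$ is isotropic, because $\tr([t,x]y+[t,y]x+[t,z]z)=0$. Consider the graphs
$$
G_{\hbar,\mu}=\{\hbar\mu\,\xi=\mathsf c(\bx)-\hbar\varpi(\bx)\}\subset E\,.
$$
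We show that all their limits at the origin are factorizable cycles on $\Ob$ supported on the $t$-axis. The claim about supports is Lemma \ref{lem:trace}, with $\epsilon=\hbar$ and with $\mu\xi+\varpi$ in place of $\xi$. For $w\in\mathfrak{gl}_n^4$, the map
\begin{equation}\label{shift}
(\bx,\xi)\longmapsto\big(\bx+\hbar\mu w,\ \xi+d\mathsf c(w)+\hbar\mu\,\mathsf c(w)-\hbar\varpi(w)\big)
\end{equation}
preserves $G_{\hbar,\mu}$. So the limits are invariant under $\im d$. Being isotropic, they also lie in $\ker d^\vee$.

To check factorization, pass to the slice where $t$ has two diagonal blocks with disjoint spectra. Restrict \eqref{shift} to block diagonal $(\bx,\xi)$ and off-diagonal $w=(w_1,w_2,w_3,0)$. As a map of $(\bx,\xi,w)$ it is a closed embedding for all $\hbar,\mu$, since $w_i$ is recovered from the component $[w_i,t]$. For $\hbar\mu\ne0$, it identifies the graph with the product of the graphs of the two blocks and the space of $w$. Taking limits proves factorizability.

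By (L), we conclude that
$$
\Gamma_{\fold}=\lim_\mu\lim_\hbar G_{\hbar,\mu}\ \simeq\ \lim_\hbar\lim_\mu G_{\hbar,\mu}=:\Gamma'.
$$

\emph{Step 2: applying $\sq$.} The zero locus of $\mathsf c-\varpi$ is $\{\zeta=0\}\subset\mR_n$, which has dimension zero. So $\sqrt e(E,\mathsf c-\varpi)$ defines an actual cycle $\gamma$ on it. This cycle is factorizable. Indeed, take $\hbar=1$ and $\mu=0$ in Step 1. The normal cone is then the product of the normal cones of the blocks with a maximal isotropic subbundle of the off-diagonal part of $E$. That subbundle is a graph over the off-diagonal part of $\Lambda$, hence positive.

The cycle $\Gamma'$ lies over a substack of dimension zero, and $\sq\Gamma'=\gamma':=\lim_\hbar\iota_{\hbar,\hbar}\gamma$. Lying over a zero-dimensional substack is preserved by $\sqcup$, $\tau_s$ and limits. On such cycles, $\sq$ takes values in actual cycles and commutes with these three operations. Thus $\sq\Log\Gamma'=\Log\gamma'$.

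On $\iota_{\hbar,\kappa}\gamma$, the matrices $x,y$ are nilpotent, $t$ is central, and
$$
[z,x]=\hbar x,\qquad[z,y]=-\hbar y,\qquad[x,y]=\kappa z\,.
$$
These cycles factorize over the spectrum of $t$. So all their limits at the origin are factorizable cycles of commuting matrices supported on the $t$-axis. In particular $\gamma'\simeq\gamma'':=\lim_\hbar\lim_\kappa\iota_{\hbar,\kappa}\gamma$. By Propositions \ref{prop:log} and \ref{prop:test}, $\overline\Pi_{n,0}\times[\A^1]$ is the class of $(\Log\gamma'')_n$.

\emph{Step 3: taking the logarithm first.} Consider the family $\iota_{\hbar,\kappa}(\tau_{s_1}\gamma\sqcup\cdots\sqcup\tau_{s_N}\gamma)$. The matrix $z$ is annihilated by $\prod_j(z-i\hbar-s_j)$ on the weight space $h=i$. The pairwise resultants of these polynomials are non-zero at $s=0$. So there is a polynomial $\delta(\hbar,s)$ with $\delta(\hbar,0)\ne0$ such that $\delta h$ is a polynomial in $z,\hbar,s$.

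Substitute $\kappa=\kappa'\delta$. Then $[x,y]=\hbar\kappa'\delta h$ vanishes on every limit at $(\hbar,\kappa',s)=0$. As in Step 2, all these limits are factorizable and supported on the $t$-axis.

Taking the limits in the order $\kappa',\hbar,s_1,\ldots,s_N$ gives $(\gamma'')^{*N}$, because for general $s$ the $N$ summands have disjoint $z$-spectra. The order $s_1,\ldots,s_N,\kappa',\hbar$ gives $\lim_\hbar\lim_\kappa\iota_{\hbar,\kappa}(\gamma^{*N})$. Both are paths, so Proposition \ref{prop:log} iii) yields
$$
\Log\gamma''\sim\lim_\hbar\lim_\kappa\iota_{\hbar,\kappa}(\Log\gamma)\,.
$$
The zero-dimensional cycle $\Log\gamma$ lies where $\zeta$ is nilpotent and $t$ has one eigenvalue. The components of this locus are $\A^1\times\prod_k\mB_{m_k}$, of dimension $1-\#\{k:m_k>0\}$. So only the components $\A^1\times\mR_{k,m}$ can occur.
\end{proof}

\subsection{Toric cycles and their relations}
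Call a cycle $Z$ of quadruples \emph{$\eta$-graded} if the following hold on it: the matrices $x,y,t$ commute and are nilpotent, $z$ has a fixed characteristic polynomial, and
$$
[z,x]=x,\qquad[z,y]=-y,\qquad[z,t]=\eta t\,.
$$
Scaling all four matrices defines $\langle Z\rangle=[\lim_\hbar\hbar Z]\in A_*(\mN_n)$. Specialization commutes with Gysin maps. So $\langle Z\rangle$ is constant in families over open subsets of $\PP^1$ in which $\eta$ and the characteristic polynomial vary regularly. Since $\mB_m$ is invariant under scaling, $R_{k,m}=\langle\lim_\kappa\iota_{1,\kappa}\mR_{k,m}\rangle$.

For $S\subset\{1,\ldots,n-1\}$, let $T_S$ be the closed substack of quadruples conjugate to
$$
x=\sum_{i\notin S}\alpha_iE_{i+1,i},\qquad y=\sum_{i\in S}\beta_iE_{i,i+1},\qquad z=\mathrm{diag}(1,\ldots,n),\qquad t=0
$$
for some scalars $\alpha_i,\beta_i$. It is smooth of dimension $-1$ and $\eta$-graded for all $\eta$. The cycle $\lim_\hbar\hbar T_\emptyset$ is non-zero, effective and contained in $\mB_n$. It is therefore a positive multiple of $\mB_n$.

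\begin{lemma}\label{lem:ribbon}
For $n=km$, a positive multiple of $R_{k,m}$ equals $\sum_{S\cap k\mathbb Z=\emptyset}\langle T_S\rangle$.
\end{lemma}
\begin{proof}
Let $Z_{\kappa,\eta}$ consist of the quadruples
$$
(e\otimes1,\ \kappa f\otimes1,\ h\otimes1+1\otimes\zeta,\ 1\otimes t)\qquad\text{on }V_k\otimes\CC^m,
$$
where $\zeta$ has eigenvalues $\eta,2\eta,\ldots,m\eta$ and $[\zeta,t]=\eta t$. By the statement about $T_\emptyset$ in size $m$, the cycle $\lim_\eta Z_{\kappa,\eta}$ is a positive multiple of $\iota_{1,\kappa}\mR_{k,m}$.

Let $U\subset\A^1$ be the set of $\eta$ for which distinct weight spaces of $h$ have disjoint $z$-spectra. It contains $0$ and $k$. The matrix $h$ is a polynomial in $z$ with coefficients regular on $U$, and $[x,y]=\kappa h$. So all limits along $\{\kappa=0\}\times U$ are $\eta$-graded. They are joined by rational curves, so they all have the same class $\langle-\rangle$. It remains to compute $\langle\lim_\kappa Z_{\kappa,k}\rangle$.

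For $\eta=k$, the eigenvalues of $z$ are consecutive. We may shift them to $1,\ldots,n$. In an eigenbasis of $z$, set
$$
x'=\sum_{k\nmid i}\alpha_iE_{i+1,i},\qquad x''=\sum_{k|i}\alpha_iE_{i+1,i},\qquad y=\sum_{k\nmid i}\beta_iE_{i,i+1}\,.
$$
Impose $\alpha_i\beta_i=\kappa\nu_i$ for $k\nmid i$, where the $\nu_i\ne0$ are the corresponding products for $V_k$, extended $k$-periodically. Let $Z'_{\kappa,u}$ consist of the quadruples
$$
\big(x'+ux'',\ y,\ z,\ (1-u)(x'+x'')^k\big).
$$
For $\kappa\ne0$, we can conjugate so that $\alpha_i=1$ for $k\nmid i$. Then $(x'+x'')^k$ is the identity of $V_k$ tensored with the shift having entries $\alpha_k,\alpha_{2k},\ldots$. It therefore commutes with $x'$, $x''$ and $y$, and it determines these entries. So for fixed $\kappa\ne0$, the $Z'_{\kappa,u}$ form a flat family of closed substacks over all of $\A^1_u$, with $Z'_{\kappa,0}=Z_{\kappa,k}$.

Moreover $x''y=yx''=0$, so $[x'+ux'',y]=\kappa h$. All limits along $\kappa=0$ are thus $k$-graded, and we may replace $u=0$ by $u=1$. There the limit is cut out by $\alpha_i\beta_i=0$ for $k\nmid i$. This is the cycle $\sum_{S\cap k\mathbb Z=\emptyset}T_S$.
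\end{proof}

For a word $w=w_1\cdots w_n$ in positive integers, write $\Des(w)=\{i:w_i>w_{i+1}\}$.

\begin{lemma}\label{lem:shuffle}
Let $n=n_1+\cdots+n_r$ with $r\ge2$ and all $n_j>0$. Then
$$
\sum_w(-1)^{|\Des(w)|}\langle T_{\Des(w)}\rangle=0\,,
$$
where $w$ runs over the words containing each letter $j$ exactly $n_j$ times.
\end{lemma}
\begin{proof}
Let $\mathsf P\subset GL_n$ be a parabolic subgroup of this type, with Levi subgroup $\mathsf L$ and nilradical $\fn$. Write $x=x_++x_-$ according to $\mathfrak{gl}_n=\mathfrak p\oplus\fn^-$. Fix $a$ in the centre of the Lie algebra of $\mathsf L$ with $r$ distinct eigenvalues. Let $Q\subset\mathfrak{gl}_n^2\times\A^1_\hbar$ be the closure of the family of pairs $(x,z)$ in $\hbar T_\emptyset$.

Over the cross $\{\hbar\epsilon=0\}$, consider the triples $(x,y,z)$ with $(x,z)\in Q_\hbar$ and $y\in\epsilon a+\fn$. Let $A$ and $B$ be the $\fn$-components of $[y,z]-\hbar y$ and $[x_+,y]$. Using $\hbar\epsilon=0$, we find
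$$
\tr(x_-A)+\tr(z_-B)=\tr\big(y([z,x]-\hbar x)\big)=0\,.
$$
So $s=(x_-,z_-;A,B)$ is an $\mathsf L$-equivariant isotropic section of $(\fn^-)^2\oplus\fn^2$. We orient this bundle by declaring $(\fn^-)^2$ positive. The zero locus of $s$ is
$$
\mathcal Z=\{x,z\in\mathfrak p,\ [z,y]=-\hbar y,\ [x,y]=0\}\,.
$$
It is $\mathsf P$-invariant, so its $\mathsf L$-equivariant and $\mathsf P$-equivariant Chow groups agree. Therefore $\sqrt e(s)$ gives classes $\theta_{\hbar,\epsilon}\in A_{-1}([\mathcal Z_{\hbar,\epsilon}/\mathsf P])$, which are compatible with specialization along both axes. The map from $[\mathcal Z/\mathsf P]$ to the stack of triples over the cross is proper. It sends the central fibre into $\mN_n$.

Suppose that $\hbar=0$ and $\epsilon\ne0$. Then $y$ is $\mathsf P$-conjugate to $\epsilon a$, so $[\mathcal Z_{0,\epsilon}/\mathsf P]$ is set-theoretically contained in $\prod_j\mB_{n_j}$. This has dimension $-r<-1$. Hence $\theta_{0,\epsilon}=0$, and so $\theta_{0,0}=0$.

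Suppose now that $\epsilon=0$ and $\hbar\ne0$. Let $v_i$ be an eigenvector of $z$ with eigenvalue $i\hbar$. The flags preserved by $z$ are $\big(\mathrm{span}\{v_i:w_i\ge j\}\big)_j$ for the words $w$ of the statement. Fix $w$ and put $S=\Des(w)$. The equation $z_-=0$ is transverse, since $z$ is regular semisimple. On its zero locus, $x_-=0$ amounts to the $|S|$ equations $\alpha_i=0$ for $i\in S$. The equation $A=0$ amounts to $\dim\fn-|S|$ independent linear equations on $y$, which leave only the entries $\beta_i$ for $i\in S$. The equation $B=0$ then holds automatically.

So this component of the zero scheme is smooth of the expected dimension, and it maps isomorphically to $\hbar T_S$. Its sign is determined by the parity of the corank of $d(x_-,z_-)$, which is $\dim\fn-|S|$. The pushforward of $\theta_{\hbar,0}$ is therefore $(-1)^{\dim\fn}\sum_w(-1)^{|\Des(w)|}\,\hbar T_{\Des(w)}$. Letting $\hbar\to0$ proves the lemma.
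\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $M_S$ and $F_S=\sum_{S'\supset S}M_{S'}$ be the monomial and fundamental bases of the quasi-symmetric functions of degree $n$ in variables $\lambda_1,\lambda_2,\ldots$ (Gessel \cite{Ge}). Define a linear map $\Phi$ from these functions to $A_{-1}(\mN_n)$ by $\Phi(F_S)=(-1)^{|S|}\langle T_S\rangle$.

The complete symmetric functions satisfy $\mathsf h_{n_1}\cdots\mathsf h_{n_r}=\sum_wF_{\Des(w)}$. By Lemma \ref{lem:shuffle}, $\Phi$ kills these products for $r\ge2$. So it maps every symmetric function into the line spanned by $\Phi(\mathsf h_n)=\langle T_\emptyset\rangle$, which is $\Q[\mB_n]$. By inclusion-exclusion,
$$
\sum_{S\cap k\mathbb Z=\emptyset}(-1)^{|S|}F_S=\sum_{S'\subset k\mathbb Z}M_{S'}=\mathsf h_m(\lambda_1^k,\lambda_2^k,\ldots)\,,
$$
and this is symmetric. Lemma \ref{lem:ribbon} now gives $R_{k,m}\in\Q[\mB_n]$. We conclude by Lemma \ref{lem:sl2}.
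\end{proof}

\section{Virtual classes of Hilbert schemes and their integrals}
We return to a projective $X$. We first relate $\mB_k$ to the cycles of the introduction, and then assemble the proofs.

\subsection{Planar cycles along a curve}
\begin{lemma}\label{lem:b}
There is a lift $b_k\in A^{SL_4}_{-1}(\mN_k)$ of $[\mB_k]$ such that $\fb_k(C)=C\cdot b_k$ in the Chow group of $\mN_k(X)|_C$. On the Hilbert scheme, let $g$ be a polynomial in the Chern classes of $\mO^{[k]}$. Then the pushforward of $g\cap\fb_k(C)$ to $X$ is
$$
\frac1k\Big(\int_{\PP^{k-1}}g\big(\mO(1)^{\oplus k}\big)\Big)[C]\,.
$$
\end{lemma}
\begin{proof}
The stack $\mB_k$ is invariant under the parabolic subgroup fixing its plane $\mathcal S$. By \eqref{change}, its equivariant class is $b_k+c_1(\mathcal S)b_k'+\cdots$, where the omitted terms involve Schubert classes of degree at least 2. Choose volume-preserving coordinates in which the fibre of $\pi$ is this plane. This gives
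$$
[B_k(C,\pi)]=C\cdot b_k+(c_1(T_\pi)\cap C)\cdot b_k'\,.
$$
As $c_1(T_{\pi_j})=-3jH$, the second term cancels in $\fb_k(C)$.

The equivariant integral of $g\cap b_k$ over the punctual Hilbert scheme lies in $\Q[c_2,c_3,c_4]$. Only its constant term survives on a curve. That term is $\int_{B_k}g$, where $B_k$ is the punctual Hilbert scheme of the plane. These numbers are known (compare \cite{BN}), but they also follow from the previous section.

Indeed, the cyclic vectors of the irreducible quadruple $\iota_{\hbar,\kappa}(\mR_{k,1})$ form a $\PP^{k-1}$ in the noncommutative Hilbert scheme, with tautological bundle $\mO(1)^{\oplus k}$. That scheme is proper over $\mathfrak{gl}_k^4/\!/GL_k$, so limits preserve Chern numbers. Since $R_{k,1}\in\Q[\mB_k]$, the Chern numbers on $B_k$ are proportional to those on $\PP^{k-1}$. To find the factor, use $x$ as a section of $\mO^{[k]}/\mO$ on $B_k$. It vanishes only at the ideal $(x,z^k)$, and it does so transversally in the chart $x=\sum_{i=1}^{k-1}a_iz^i$. So $\int_{B_k}c_{k-1}=1$, while $\int_{\PP^{k-1}}c_{k-1}=k$.
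\end{proof}

On a resolution of $B_k(C,\pi)$, the universal sheaf is supported on the graph of the map to $X$. By d\'evissage, its K-theory class is the pushforward of $\mO^{[k]}$ along this graph. In particular $L^{[k]}=L\otimes\mO^{[k]}$ there, so Lemma \ref{lem:b} gives
\begin{equation}\label{ck}
\rho_*\big(c_k(L^{[k]})\cap\fb_k(C)\big)=\Delta_{k*}\big(c_1(L)\cap C\big)\,.
\end{equation}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{thm:local}, $\overline\Pi_{k,0}=-a_k[\mB_k]$ for some $a_k\in\Q$ independent of $X$. By Proposition \ref{prop:test} and \eqref{change}, both $\Pi_{k,0}+a_kb_k$ and $\Pi_{k,1}$ lie in the submodule generated by $c_2,c_3,c_4$. So \eqref{univ} shows that $\Pi_k=-a_k[\Sigma]\cdot b_k$ up to classes supported in codimension at least 2 in $\Sigma$. Such supports are negligible. By Lemma \ref{lem:neg}, we may substitute $-a_k[\Sigma]\cdot b_k$ for $\Pi_k$ in Proposition \ref{prop:exp}.

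The Thom--Porteous formula gives $[\Sigma]=-p^*c_3(X)$ on $P$. We now replace $-[\Sigma^{(i)}]$ by $p^*C_i$ for $i=1,\ldots,r$ in turn. For this we use the moving lemma of Bloch and Levine \cite[Part I, \S II.3.5]{Le} in the following form. On a smooth projective variety, let a rationally trivial cycle meet finitely many given subvarieties properly. Then it equals $Z_0-Z_1$ for a family $Z$ over $\A^1$, each of whose components has fibres at $0$ and $1$ meeting these subvarieties properly.

Apply this on the projective completion of $P$. The cycle is $[\overline\Sigma]+p^*C_i$, made rationally trivial by adding a cycle at infinity in general position. The subvarieties are the components of $p^{-1}(C_j)$ for $j<i$. On $P^{\oplus r}$, the fibres of $Z$ at $0$ and $1$ then meet the supports of all other factors in codimension at least 6. Lemma \ref{lem:neg} iii), applied to a cycle representing $Z\cdot b_k$, allows the replacement. By Lemma \ref{lem:b}, this proves \eqref{eq:main} on $\mM_n$ with $a_k$ in place of $d_k$.

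To find $a_k$, take $X$ a smooth sextic and $L=\mO(j)$ with $j>0$. Then $\nu=c_1(L)\cdot c_3(X)=-420j$. By \eqref{ck}, the left-hand side of \eqref{CK} is $\exp(\nu\sum a_kq^k)$. Our orientation gives $a_1=1$. By Park's theorem \cite[Cor. 0.3]{Pa}, the coefficient of $q^n$ agrees up to sign with that of $M(q)^\nu$ for every $j$. Both coefficients are polynomials in $\nu$ with leading term $\nu^n/n!$, so they are equal. Hence $a_k=d_k$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:CK} and \ref{cor:desc}]
Under $\sqcup$, top Chern classes of tautological bundles multiply and descendents add. So it is enough to treat one factor $\fb_k(C)$. Corollary \ref{cor:CK} then follows from \eqref{ck}.

On $\fb_k(C)$, the universal sheaf is in K-theory the pushforward of $\mO^{[k]}$ along the graph of the map to $X$. On $C\times\PP^{k-1}$, the family $\mathcal G$ is the pushforward of $\mO(1)^{\oplus k}$ along the corresponding graph. By Grothendieck--Riemann--Roch, their descendents are the same polynomials in classes from $X$ and in the Chern classes of the respective rank $k$ bundle. By Lemma \ref{lem:b}, the integrals over $\fb_k(C)$ and over $\frac1k[C\times\PP^{k-1}]$ agree. This proves Corollary \ref{cor:desc}.
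\end{proof}

\end{document}
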